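\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\RR{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\Re{\operatorname{Re}}
\def\dv{\operatorname{div}}

\begin{document}

\begin{center}
{\Large\bf Non-uniqueness for the dynamic Signorini problem\\ in linear elasticity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\renewcommand{\abstractname}{}
\begin{abstract}
\noindent{\sc Abstract.} This article concerns the motion of a linearly elastic body in frictionless contact with a rigid foundation. We show that the data do not determine the motion, even among classical solutions with exact energy balance. For every smooth isotropic body in dimension $n\geq2$ we construct a smooth force for which two smooth solutions start from rest. In a half-plane we obtain two classical solutions with no force and polynomial initial data. Both constructions treat the response of the boundary as a memory operator and use the speeds at which its symmetric part is negative.
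\end{abstract}

\noindent{\it Key words:} Unilateral contact; elastodynamics; non-uniqueness; memory; Rayleigh waves

\section{Introduction}

When an elastic body meets a rigid support, the region of contact and the pressure on it are unknowns of the motion. For small displacements and without friction, the standard model couples linear elasticity with Signorini's conditions: the body does not penetrate the support, the support can only push, and it pushes only where there is contact.

Let $\Omega\subset\RR^n$, $n\geq2$, be a bounded domain with smooth boundary and outer normal $\nu$. The density $\rho$ and the Lam\'e parameters $\lambda,\mu$ are positive functions in $C^\infty(\bar\Omega)$. Throughout the paper we write
$$\sigma(u)=\lambda(\dv u)I+\mu(\nabla u+\nabla u^T),\qquad Pu=\rho\,\partial_t^2u-\dv\sigma(u).$$
The dynamic Signorini problem is to find a displacement $u$ and a contact pressure $p$ such that
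\begin{equation}\label{S}
\left\{\begin{array}{ll}
Pu=f&\text{in }(0,T)\times\Omega,\\
\sigma(u)\nu=-p\nu&\text{on }(0,T)\times\partial\Omega,\\
p\geq0,\quad u\cdot\nu\leq0,\quad p\,(u\cdot\nu)=0&\text{on }(0,T)\times\partial\Omega,\\
u|_{t=0}=u_0,\quad\partial_tu|_{t=0}=u_1.
\end{array}\right.
\end{equation}
We call $-u\cdot\nu$ the {\it gap}. The question studied here is whether $f$, $u_0$ and $u_1$ determine $u$.

The static problem has been understood since the work of Fichera \cite{Fi}. Dynamic contact problems were put in variational form by Duvaut and Lions \cite{DL}, and the well-posedness of \eqref{S} is a long-standing open problem; see the accounts in \cite{CHR,DEP,EJK,St}. The positive results concern other models. Lebeau and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy for the scalar wave equation in a half-space. Kim \cite{Ki} obtained weak solutions of the scalar problem in a bounded domain. The one-dimensional bar is well posed \cite{DPPR}, and weak solutions exist for several viscoelastic laws \cite{EJK,PS}. To our knowledge, uniqueness for \eqref{S} with $n\geq2$ has been neither proved nor disproved.

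Two groups of earlier results bear on a negative answer. First, a point mass above a floor can have two energy-conserving motions under a $C^\infty$ force, with infinitely many impacts accumulating at the initial time \cite{Sc}. Analytic data restore uniqueness for systems with finitely many degrees of freedom \cite{Ba}. That mechanism does not carry over to continua in general, as \cite{LS} shows. Second, a load moving steadily over a half-plane displaces the surface against the direction of the load when its speed lies between the Rayleigh and shear speeds \cite{CH}. This sign reversal is known to produce paradoxes for steadily moving punches \cite{CR,GB}. Those are stationary problems in a moving frame, with the speed imposed from outside.

We show that the initial value problem itself has several solutions. Theorem \ref{T1} gives two $C^\infty$ solutions for every body as above, near any prescribed boundary point. Theorem \ref{T2} gives two $C^2$ solutions in a half-plane with $f=0$ and polynomial initial data. Thus neither smoothness, nor conservation of energy, nor analyticity of the data restores uniqueness. In both examples one solution has no contact pressure. In the other, a contact zone appears spontaneously and travels slightly faster than the Rayleigh wave.

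Our positivity condition on a memory kernel is modeled on the treatment of attenuation in thermoacoustic tomography by Acosta and Palacios \cite{AP}. They pair a causal convolution with its adjoint, which integrates over the future. The cross terms then cancel, and positive-definiteness of the kernel makes their error operator a contraction. They also control the memory term with weights that do not increase in time. Problem \eqref{S} has no constitutive memory, but eliminating the interior leaves a memory operator on the boundary. Positivity of its symmetric part would imply uniqueness. Here we go in the opposite direction: from a speed at which the symmetric part is negative we build a pressure that sustains itself, and a weight decreasing in time shows that curvature, heterogeneity and the remote past do not disturb it.

Section 2 introduces the boundary memory operator and computes its symbol in a half-plane. Section 3 treats an arbitrary body, and Section 4 the problem without forces. The appendix contains the estimates for the linear traction problem.

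\section{Preliminaries}

\subsection{Direct problem}

We call a function {\it causal} if it vanishes for $t\leq0$. For every smooth causal $g$ on $(-\infty,T]\times\partial\Omega$ there is a unique smooth causal solution of
\begin{equation}\label{direct}
Pw=0\ \text{ in }\Omega,\qquad\sigma(w)\nu=-g\nu\ \text{ on }\partial\Omega,
\end{equation}
and it obeys finite speed of propagation (see the appendix). The {\it boundary response} is
$$\cR g=-w\cdot\nu|_{\partial\Omega}.$$
It is the change of the gap caused by the pressure $g$, and its value at time $t$ depends on the history of $g$ up to time $t$.

Let $d$ be the distance to $\partial\Omega$. For any smooth vector field $q$,
\begin{equation}\label{lift}
\sigma(d\,q)\nu=-\mu q-(\lambda+\mu)(q\cdot\nu)\nu\quad\text{on }\partial\Omega,
\end{equation}
and the right side is an invertible linear function of $q$. Hence we can prescribe both the boundary values and the traction of a smooth field. The field can be taken causal if the data are, and supported in a thin collar over their support.

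We will need estimates that are uniform under magnification. Let $\cO$ be one of the domains $\ell^{-1}(\Omega-x_*)$, with $x_*\in\bar\Omega$ and $0<\ell\leq1$, carrying the coefficients $(\rho,\lambda,\mu)(x_*+\ell y)$. We also allow $\cO$ to be a half-space with the coefficients frozen at a point of $\bar\Omega$. For functions of $(\tau,y)\in(-\infty,0]\times\bar\cO$ set
$$|V|_N=\max_{j\leq N}\ \sup\,e^{-\tau/2}|\partial^jV|,$$
where $\partial^j$ stands for any space-time derivative of order $j$.

\begin{lemma}\label{Lest}
Suppose that $|W|_N$ and $|G|_N$ are finite for all $N$, that $PW=0$ in $\cO$, and that $\sigma(W)\nu=-G\nu$ on $\partial\cO$. Then for every $N$ there are $C$ and $N'$, independent of $x_*$ and $\ell$, such that $|W|_N\leq C|G|_{N'}$. In particular $G=0$ implies $W=0$.
\end{lemma}

The proof is given in the appendix.

\subsection{Energy and positive-definite kernels}

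A {\it classical solution} of \eqref{S} is one of class $C^2$ up to the boundary. Such a solution also solves the variational inequality associated with \eqref{S}. The set $\{p>0\}$ is open and $u\cdot\nu$ vanishes on it, so $p\,\partial_tu\cdot\nu=0$ on the boundary. Therefore every classical solution satisfies the energy balance
\begin{equation}\label{energy}
\frac{d}{dt}\int_\Omega\big(\rho|\partial_tu|^2+\sigma(u):\nabla u\big)dx=2\int_\Omega f\cdot\partial_tu\,dx.
\end{equation}

The counterpart for $\cR$ of the sign condition in \cite{AP} is the following.

\begin{condition}\label{C1}
There is $\gamma\geq0$ such that $\int_0^T\!\int_{\partial\Omega}e^{-2\gamma t}(\cR g)\,g\,dS\,dt>0$ for every smooth causal $g\not\equiv0$.
\end{condition}

This condition implies uniqueness of smooth solutions. Indeed, take two of them with the same data, with pressures $p_1,p_2$ and gaps $a_1,a_2$. Their difference vanishes to infinite order at $t=0$, so $a_1-a_2=\cR(p_1-p_2)$, while
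$$(p_1-p_2)(a_1-a_2)=-p_1a_2-p_2a_1\leq0.$$

Condition \ref{C1} involves only the sum of $\cR$ and its adjoint. In a half-plane $\cR$ is a convolution with a symbol $m(s,\xi)$, $\Re s=\gamma$. The adjoint integrates over the future and has symbol $\bar m$, so only $\Re m$ matters. For the scalar wave equation $m=(s^2+\xi^2)^{-1/2}$ has positive real part, and this positivity underlies \cite{LS}. We now compute $m$ for elasticity.

\subsection{The kernel of a half-plane}

Consider $\RR^2_+=\{(x,y):y>0\}$ with constant coefficients. Let $c_s^2=\mu/\rho$ and $c_p^2=(\lambda+2\mu)/\rho$. For $\Re s>0$ and $\xi\in\RR$ put
$$\alpha=\sqrt{\xi^2+s^2/c_p^2},\qquad\beta=\sqrt{\xi^2+s^2/c_s^2},\qquad D=(\beta^2+\xi^2)^2-4\xi^2\alpha\beta,$$
where the roots have positive real part. These functions extend continuously to $\Re s\geq0$.

We use the following classical fact about the Rayleigh function $D$ \cite[\S5.11]{Ac}. There is $c_R\in(0,c_s)$ such that the only zeros of $D(\cdot,1)$ in $\Re s\geq0$ are a double zero at $0$ and simple zeros at $\pm ic_R$. Since $D$ is homogeneous of degree four, even in $\xi$, and $D(s,0)=s^4/c_s^4$, it follows that
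\begin{equation}\label{Dlow}
|D(s,\xi)|\geq C^{-1}|s|^2\,|s+ic_R\xi|\,|s-ic_R\xi|.
\end{equation}
Define
$$U(s,\xi,y)=\frac1{\mu D}\left[(\beta^2+\xi^2)\binom{-i\xi}{\alpha}e^{-\alpha y}+2\xi\alpha\binom{i\beta}{-\xi}e^{-\beta y}\right].$$
A direct computation shows that $e^{st+i\xi x}U$ solves \eqref{direct} with $g=e^{st+i\xi x}$. Its second component at $y=0$ gives the symbol of $\cR$,
$$m(s,\xi)=\frac{\alpha s^2}{\mu c_s^2D},$$
which is even in $\xi$ and homogeneous of degree $-1$. With $\Lambda=|s|+|\xi|$ we also have
\begin{equation}\label{Ubound}
|\partial_y^jU|\leq C_j\Lambda^{3+j}|D|^{-1}\qquad(y\geq0).
\end{equation}

On the interval $c_R<v<c_s$ the function $D(iv,1)$ is real and does not vanish, and it equals $1$ at $v=c_s$. Hence $m(\cdot,1)$ is holomorphic near $\pm iv$, and
\begin{equation}\label{neg}
k(v):=-m(\pm iv,1)=\frac{v^2\sqrt{1-v^2/c_p^2}}{\mu c_s^2D(iv,1)}>0\qquad(c_R<v<c_s).
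\end{equation}
This is the sign reversal of \cite{CH}. From now on we fix a speed $c\in(c_R,c_s)$ and write $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

\begin{lemma}\label{Lsym}
On the line $\Re s=1$,
$$\big|m(s,\xi)+k(c)\langle\xi\rangle^{-1}\big|\leq C\,|s+ic\xi|^2\langle\xi\rangle^{-2}.$$
\end{lemma}

\begin{proof}
Both factors $|s\pm ic_R\xi|$ are at least $1$, and the larger one is at least $C^{-1}\Lambda$. By \eqref{Dlow}, $m$ is therefore bounded on $\Re s=1$. This proves the estimate where $|s+ic\xi|\geq\theta\langle\xi\rangle$, for any fixed $\theta>0$.

In the remaining region, with $\theta$ small, $|\xi|$ is large because $|s+ic\xi|\geq1$, and $s/|\xi|$ is close to $\mp ic$. Writing $m(s,\xi)=|\xi|^{-1}m(s/|\xi|,1)$ we get
$$\big|m(s,\xi)+k(c)|\xi|^{-1}\big|\leq C|s+ic\xi|\,\xi^{-2}.$$
Finally, $|\xi|^{-1}-\langle\xi\rangle^{-1}=O(\xi^{-2})$.
\end{proof}

The inverse Fourier transform of $\langle\xi\rangle^{-1}$ is $B(x)=\pi^{-1}K_0(|x|)$, where $K_0$ is the modified Bessel function. It is positive, decreases with $|x|$, and tends to $+\infty$ as $x\to0$. Lemma \ref{Lsym} thus says that on loads travelling with speed $c$, the response is convolution with the negative kernel $-k(c)B$, up to a bounded error.

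\section{Non-uniqueness in an arbitrary body}

The main result of this section holds in every dimension $n\geq2$ and needs no geometric hypothesis.

\begin{theorem}\label{T1}
Let $\Omega$, $\rho$, $\lambda$, $\mu$ be as in Section 1, let $x_0\in\partial\Omega$, and let $\cN$ be a neighborhood of $x_0$. There are $T>0$ and a force $f\in C^\infty([0,T]\times\bar\Omega)$ for which \eqref{S}, with $u_0=u_1=0$, has two solutions
$$u,\tilde u\in C^\infty([0,T]\times\bar\Omega).$$
The functions $f,u,\tilde u$ are supported in $[0,T]\times\cN$ and vanish to infinite order at $t=0$. The contact pressure of $u$ is identically zero. The contact pressure of $\tilde u$ is nonzero somewhere at every time $t\in(0,T]$.
\end{theorem}

\begin{remark}
Both solutions satisfy \eqref{energy}. Since they vanish outside $\cN$, the theorem remains true if part of the boundary away from $x_0$ is clamped or free. A translation in time gives non-uniqueness on intervals of any length, and multiplication by a positive constant makes the force as small as we wish.
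\end{remark}

The main step is to find a pressure $g\geq0$, starting from zero, with $\cR g<0$ on its support for $t>0$. We first do this in the half-plane, with the coefficients frozen at $x_0$, for a load that has been growing since $t=-\infty$. The speeds $c_R<c<c_s$ refer to these frozen coefficients.

\begin{lemma}\label{Ltravel}
There are $\delta>0$ and $0\leq\chi\in C_0^\infty(-\delta,\delta)$, with $\chi(0)>0$, such that the following holds. Problem \eqref{direct} in $\RR^2_+$ with pressure $e^t\chi(x-ct)$ has a smooth solution $W^0$, all of whose derivatives are $O(e^t)$ uniformly in $(x,y)$, and
$$W^0_2(t,x,0)=e^th_0(x-ct),\qquad h_0<0\ \text{ on }[-2\delta,2\delta].$$
\end{lemma}

\begin{proof}
Take any such $\chi$ with $\int\chi=1$, and set
$$W^0=\frac1{2\pi}\int e^{st+i\xi x}\,U(s,\xi,y)\,\hat\chi(\xi)\,d\xi,\qquad s=1-ic\xi.$$
This field is real and has the required pressure. The bounds follow from \eqref{Dlow} and \eqref{Ubound}. On the path of integration $s+ic\xi=1$, and $|\hat\chi|\leq1$, so Lemma \ref{Lsym} gives
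$$|h_0+k(c)B*\chi|\leq C,$$
with $C$ independent of $\delta$ and $\chi$. On $[-2\delta,2\delta]$ we obtain $h_0\leq C-k(c)B(3\delta)$, which is negative for small $\delta$.
\end{proof}

To make the load start at $t=0$ we let its width shrink and its growth rate blow up at the same pace. For $t>0$ and $x\in\RR^n$ define
\begin{equation}\label{g}
z(t,x)=\frac{|x-x_0|-ct}{t^2},\qquad g(t,x)=e^{-1/t}\chi\big(z(t,x)\big),
\end{equation}
and let $g=0$ for $t\leq0$. On the boundary, $g$ lives on a thin ring expanding from $x_0$ with speed $c$.

Take $T\leq\min\{1,c/(4\delta)\}$. Then $|z|\leq2\delta$ implies $ct/2\leq|x-x_0|\leq2ct$. As $z$ is homogeneous of degree $-1$ in $(t,x-x_0)$, on that set $|\partial^jz|\leq C_jt^{-1-j}\leq C_jt^{-2j}$ for $j\geq1$. Consequently
\begin{equation}\label{gbound}
|\partial^jg|\leq C_j\,t^{-2j}e^{-1/t},
\end{equation}
and $g$ is smooth and causal. Let $w$ be the corresponding solution of \eqref{direct}.

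\begin{lemma}\label{Lring}
We have $|\partial^jw|\leq C_j\,t^{2-2j}e^{-1/t}$ on $(0,T]\times\bar\Omega$. Moreover, if $T$ is small enough,
$$\cR g<0\quad\text{on}\quad\Gamma=\{(t,x)\in(0,T]\times\partial\Omega:\ |z(t,x)|\leq2\delta\}.$$
\end{lemma}

\begin{proof}
Given $(t_*,x_*)\in(0,T]\times\bar\Omega$, put $\ell=t_*^2$ and, for $\tau\leq0$,
$$W(\tau,y)=\ell^{-1}e^{1/t_*}w(t_*+\ell\tau,x_*+\ell y),\qquad G(\tau,y)=e^{1/t_*}g(t_*+\ell\tau,x_*+\ell y).$$
These functions solve the problem of Lemma \ref{Lest} in $\ell^{-1}(\Omega-x_*)$ and vanish for $\tau\leq-1/t_*$. For $t=t_*+\ell\tau>0$ let $q=1/t-1/t_*$. Then
$$q=|\tau|\,t_*/t\geq|\tau|,\qquad t_*/t=1+t_*q\leq1+q.$$
By \eqref{gbound},
$$|\partial^jG|\leq C_j(1+q)^{2j}e^{-q}\leq C_j'e^{\tau/2}.$$
Lemma \ref{Lest} now gives $|W|_N\leq C_N$, uniformly in $(t_*,x_*)$. At $\tau=0$ this is the first assertion.

Suppose the second assertion fails for every $T$. Then there are $t_i\to0$ and $x_i\in\partial\Omega$ with $|z(t_i,x_i)|\leq2\delta$ and $\cR g(t_i,x_i)\geq0$. Put $r_i=|x_i-x_0|$, so that $r_i/t_i\to c$. After passing to a subsequence,
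$$z(t_i,x_i)\to z_*\in[-2\delta,2\delta],\qquad\omega_i=(x_i-x_0)/r_i\to\omega,$$
where $\omega$ is a unit vector tangent to $\partial\Omega$ at $x_0$. Choose orthonormal coordinates with $y_1=\omega\cdot y$ and $y_n=-\nu(x_0)\cdot y$.

Let $W_i,G_i$ be the functions above for the base point $(t_i,x_i)$, with $\ell_i=t_i^2$. For bounded $(\tau,y)$,
$$|x_i+\ell_iy-x_0|=r_i+\ell_i\,\omega_i\cdot y+O(\ell_i^2/r_i),$$
while $\ell_i/r_i\to0$ and $q\to-\tau$. Therefore, locally uniformly,
$$G_i\to e^\tau\chi(z_*+y_1-c\tau).$$
On bounded sets, the magnified boundaries are graphs converging in $C^\infty$ to $\{y_n=0\}$, and the coefficients converge to their values at $x_0$. We flatten the boundaries and apply the Arzel\`a--Ascoli theorem. A subsequence of $W_i$ converges locally, with all derivatives, to a solution $W_\infty$ in the half-space $\{y_n\geq0\}$. It has the limiting pressure, and all the norms $|W_\infty|_N$ are finite.

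Another such solution is the field whose first and last components are those of $W^0(\tau,z_*+y_1,y_n)$ and whose other components vanish. By Lemma \ref{Lest} the two coincide. Hence
$$\ell_i^{-1}e^{1/t_i}\,\cR g(t_i,x_i)=-W_i(0,0)\cdot\nu(x_i)\longrightarrow h_0(z_*)<0,$$
which is a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T1}.}
As in the example of \cite{Sc}, we choose the two motions first and the force afterwards. Let $h=\cR g$. By finite speed of propagation, $w$ is supported in $\{|x-x_0|\leq Ct\}$. So for small $T$ there is $0\leq\psi\in C_0^\infty(\cN)$ equal to $1$ on the support of $w(t,\cdot)$ for all $t\leq T$. By Lemma \ref{Lring} we may assume that $h<0$ on $\Gamma$, and there is $C_0$ with $|h|\leq C_0e^{-1/t}$.

Take $\eta\in C_0^\infty(-2\delta,2\delta)$ with $0\leq\eta\leq1$ and $\eta=1$ on $[-\delta,\delta]$. On $(0,T]\times\partial\Omega$ define
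$$\zeta=\eta(z),\qquad a=-\zeta h+(1-\zeta)\,C_0\psi e^{-1/t}.$$
The derivatives of $\zeta$ grow at most like powers of $1/t$. By Lemma \ref{Lring}, $a$ therefore extends to a smooth causal function. Since $\zeta$ is supported in $\Gamma$,
\begin{equation}\label{gaps}
a\geq0,\qquad a+h=(1-\zeta)\big(C_0\psi e^{-1/t}+h\big)\geq0,\qquad g\,(a+h)=0.
\end{equation}

Using \eqref{lift}, choose a smooth causal field $u$, supported in $\cN$, with $u=-a\nu$ and $\sigma(u)\nu=0$ on $\partial\Omega$. Set
$$f=Pu,\qquad\tilde u=u+w.$$
Then $P\tilde u=f$ as well. The field $u$ has gap $a$ and pressure $0$, and $\tilde u$ has gap $a+h$ and pressure $g$. By \eqref{gaps}, both solve \eqref{S} with zero initial data. For small $t$ there are boundary points with $|x-x_0|=ct$, and at those points $g=e^{-1/t}\chi(0)>0$. \hfill$\blacksquare$

\begin{remark}
A common regularization of \eqref{S} is the penalty law $p=\kappa^{-1}(u\cdot\nu)_+$, with $\kappa\to0$. Its selection is not stable under small changes of the force. The field $u$ solves the penalized problem with force $f$ for every $\kappa>0$. Now choose a smooth causal $Z$ with zero traction and $Z\cdot\nu=g$. By \eqref{gaps}, $\big((\tilde u+\kappa Z)\cdot\nu\big)_+=\kappa g$. So $\tilde u+\kappa Z$ solves the penalized problem with force $f+\kappa PZ$, and this force tends to $f$ in $C^\infty$.
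\end{remark}

\section{Non-uniqueness without forces}

The force in Theorem \ref{T1} is not analytic, and it acts right at the place of contact. In view of \cite{Ba}, one might hope that free motions with analytic data are unique. The next theorem shows that they are not. Its proof uses homogeneous solutions and their representation by Cauchy integrals, a classical tool in elastodynamics \cite{Wi}.

\begin{theorem}\label{T2}
Let $\Omega=\RR^2_+$, with constant $\rho,\lambda,\mu>0$, and let $f=0$. There are polynomial initial data for which \eqref{S} has two classical solutions $u,\tilde u$, defined for all $t\geq0$, with the following properties.
\begin{enumerate}
\item[(i)] $u$ is a homogeneous polynomial of degree four in $(t,x,y)$. Its pressure is zero, and its gap is positive except at $(t,x)=(0,0)$.
\item[(ii)] $\tilde u-u$ has compact support at each time. The pressure of $\tilde u$ is a positive multiple of $\big((x-c_1t)(c_2t-x)\big)_+^{3/2}$, where $c_R<c_1<c_2<c_s$.
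\end{enumerate}
\end{theorem}

\begin{remark}
Regarded as plane strain motions, $u$ and $\tilde u$ also solve \eqref{S} in a half-space of any dimension. A version with finite energy is given in Corollary \ref{Cor}.
\end{remark}

Let $c_1=c-\epsilon$ and $c_2=c+\epsilon$, with $\epsilon>0$ small. In this section $g$ denotes the causal function
$$g(t,x)=\frac1{9\pi\epsilon^4}\big((x-c_1t)(c_2t-x)\big)_+^{3/2},\qquad t>0,$$
normalized so that $\int g(1,x)\,dx=1/24$. The substitution $t=t_1+t_2$, $x=c_1t_1+c_2t_2$ gives
$$\hat g(s,\xi):=\iint e^{-st-i\xi x}g\,dx\,dt=(s+ic_1\xi)^{-5/2}(s+ic_2\xi)^{-5/2},$$
with principal branches. We set
\begin{equation}\label{w}
w(t,x,y)=\frac1{(2\pi)^2}\iint e^{st+i\xi x}\,U(s,\xi,y)\,\hat g(s,\xi)\,d\omega\,d\xi,\qquad s=1+i\omega.
\end{equation}

\begin{lemma}\label{Lreg}
The field $w$ is a real, causal, $C^2$ solution of \eqref{direct}. It is homogeneous of degree four and supported in a cone $|(x,y)|\leq Ct$. Thus $w_2(t,x,0)=t^4H(x/t)$ for $t>0$, with $H$ continuous and compactly supported. Moreover,
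\begin{equation}\label{Hlog}
\big|H+k(c)\,B*g(1,\cdot)\big|\leq C\quad\text{on }\RR,
\end{equation}
with $C$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
Let $q_j=|s+ic_j\xi|\geq1$. By \eqref{Ubound}, $w$ is $C^2$ up to the boundary provided that $\Lambda^5|D|^{-1}(q_1q_2)^{-5/2}$ is integrable. In checking this we let the constants depend on $\epsilon$. Fix a small $\theta>0$.

Where $\min q_j\leq\theta\Lambda$, \eqref{Dlow} gives $|D|\geq C^{-1}\Lambda^4$. Since $\Lambda\leq C(q_1+q_2)$, the function is at most $C(q_1+q_2)(q_1q_2)^{-5/2}$ there. This is integrable in the variables $\omega+c_j\xi$. Elsewhere the function is at most $C|D|^{-1}$. This is integrable by \eqref{Dlow} and the Cauchy--Schwarz inequality in $\xi$. So $w$ is $C^2$, solves \eqref{direct}, and satisfies $|w|\leq Ce^t$. It is real because $U\hat g$ turns into its conjugate under $(s,\xi)\mapsto(\bar s,-\xi)$.

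By holomorphy in $s$, the line $\Re s=1$ in \eqref{w} can be replaced by any line $\Re s=L>0$. As $U\hat g$ is homogeneous of degree $-6$ when $y$ is rescaled accordingly, $w$ is homogeneous of degree four. Then $|w(t,\cdot)|\leq CL^{-4}e^{Lt}$ for every $L>0$, so $w$ is causal. Finite speed of propagation gives the statement on the support.

To prove \eqref{Hlog}, take the second component of \eqref{w} at $t=1$, $y=0$, and replace $m$ by $-k(c)\langle\xi\rangle^{-1}$. This yields $-k(c)B*g(1,\cdot)$. Since $|s+ic\xi|\leq\max q_j$, Lemma \ref{Lsym} bounds the error by
$$C\iint\langle\xi\rangle^{-2}(\max q_j)^2(q_1q_2)^{-5/2}\,d\omega\,d\xi\leq C\iint\langle\xi\rangle^{-2}\big(q_1^{-3}+q_2^{-3}\big)\,d\omega\,d\xi.$$
The last integral is finite and does not depend on $\epsilon$.
\end{proof}

The second lemma shows that in the contact zone the response is exactly a polynomial, and that this polynomial has the right sign on the whole line.

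\begin{lemma}\label{Lquartic}
If $\epsilon$ is small enough, there is a polynomial $Q$ of degree exactly four such that
$$Q>0\ \text{ on }\RR,\qquad Q+H\geq0\ \text{ on }\RR,\qquad Q+H=0\ \text{ on }[c_1,c_2].$$
\end{lemma}

\begin{proof}
We first compute $H^{(5)}$. The transform of $t^4H(x/t)$ is $m\hat g$. Integrating in $t$, and then by parts in $v$, we find for $\Re s>0$
$$i\,m(s,1)\hat g(s,1)=i\,5!\int\frac{H(v)\,dv}{(s+iv)^6}=\Big\langle H^{(5)},\frac1{s+iv}\Big\rangle.$$
We add to this identity its complex conjugate, which is the contribution of the adjoint kernel. The skew part of $(s+iv)^{-1}$ cancels and the Poisson kernel remains. Hence, in the sense of distributions,
\begin{equation}\label{poisson}
H^{(5)}(v)=\frac1\pi\lim_{\gamma\to0^+}\Re\big[i\,m(\gamma-iv,1)\,\hat g(\gamma-iv,1)\big].
\end{equation}

Let
$$\Theta(s)=(s+ic_1)^{3/2}(s+ic_2)^{3/2}=\big((s+ic)^2+\epsilon^2\big)^{3/2}.$$
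Differentiation gives $\Theta^{(4)}(s)=9\epsilon^4\hat g(s,1)$, and $\partial_s^4=\partial_v^4$ along $s=\gamma-iv$. The function $\Theta$ is continuous up to the imaginary axis, where
$$\Re\big[i\Theta(-iv)\big]=-S(v),\qquad S(v):=\operatorname{sgn}(v-c)\,\big((v-c)^2-\epsilon^2\big)_+^{3/2}.$$
On $(c_R,c_s)$, $m(\gamma-iv,1)$ converges locally in $C^\infty$ to the real function $-k(v)$. So \eqref{poisson} becomes
\begin{equation}\label{H5}
H^{(5)}=\frac{k\,S^{(4)}}{9\pi\epsilon^4}\quad\text{in }\mathcal D'(c_R,c_s).
\end{equation}

Next we integrate this equation. Put
$$F_v(r)=\frac{(v-r)^4}{24}\,k(r),\qquad\text{so that}\qquad F_v^{(4)}(r)=k(r)+O(|v-r|).$$
Fix $\delta>0$ so small that $J=[c-\delta,c+\delta]\subset(c_R,c_s)$, that $F_v^{(4)}(r)>0$ for $v,r\in J$, and that $k(c)B(2\delta)/24$ exceeds the constant in \eqref{Hlog}. For $\epsilon\leq\delta/2$, \eqref{Hlog} then gives
\begin{equation}\label{Hsign}
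H<0\ \text{ on }J,\qquad|H|\leq C\ \text{ outside }J,
\end{equation}
uniformly in $\epsilon$. It also shows that $H(v)$ stays bounded as $\epsilon\to0$, for each fixed $v\neq c$. For $v\in J$ define
$$Y(v)=\frac1{9\pi\epsilon^4}\int_c^vS(r)\,F_v^{(4)}(r)\,dr.$$
Since $S$ has the sign of $r-c$ and vanishes on $[c_1,c_2]$, we have $Y\geq0$ on $J$ and $Y=0$ on $[c_1,c_2]$.

If $S$ were smooth, four integrations by parts would turn the integral into $\int_c^vF_vS^{(4)}dr$, whose fifth derivative is $kS^{(4)}$. The boundary terms vanish because $S=0$ near $c$ and $F_v$ has a fourth order zero at $v$. By mollifying $S$ we conclude that $Y$ satisfies the same equation \eqref{H5} as $H$. Therefore, on $J$,
$$Q:=Y-H$$
is a polynomial of degree at most four. We extend it to $\RR$. On $J$ we have $Q+H=Y$, and $Q>0$ by \eqref{Hsign}. All three assertions thus hold on $J$.

It remains to look outside $J$. As $\epsilon\to0$, $S(r)\to(r-c)^3$ uniformly on $J$. For $v\in J\setminus\{c\}$ this gives
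$$\epsilon^4Q(v)\longrightarrow\frac1{9\pi}\int_c^v(r-c)^3F_v^{(4)}(r)\,dr=\frac{6F_v(c)}{9\pi}=\frac{k(c)}{36\pi}(v-c)^4.$$
Polynomials of degree at most four that converge pointwise on an interval have convergent coefficients. Hence, for small $\epsilon$, $Q$ has degree four and
$$Q(v)\geq C^{-1}\epsilon^{-4}(v-c)^4\quad\text{for }|v-c|\geq\delta.$$
By \eqref{Hsign}, $Q>|H|$ outside $J$ once $\epsilon$ is small.
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.}
By Lemma \ref{Lquartic}, $a(t,x)=t^4Q(x/t)$ is a positive definite quartic form. We look for a field $u=\sum_{j=0}^4y^jv_j(t,x)$ with
$$v_0=(0,a),\qquad v_1=(-\partial_xa,0).$$
These choices make the gap equal to $a$ and the traction equal to zero. The coefficient of $\partial_y^2$ in $P$ is the invertible matrix $-\operatorname{diag}(\mu,\lambda+2\mu)$. So the equation $Pu=0$ determines $v_{j+2}$ from second derivatives of $v_j$ and first derivatives of $v_{j+1}$. Each $v_j$ is a homogeneous polynomial of degree $4-j$, and the recursion stops at $j=4$. This gives (i).

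Let $\tilde u=u+w$. By Lemma \ref{Lreg} it is a $C^2$ solution of $P\tilde u=0$ with the same initial data as $u$, and its pressure is $g\geq0$. For $t>0$ its gap is $t^4(Q+H)(x/t)$. By Lemma \ref{Lquartic} this is nonnegative and vanishes on the support of $g$. Hence $\tilde u$ solves \eqref{S}, and (ii) holds. \hfill$\blacksquare$

\begin{corollary}\label{Cor}
Let $\Omega\subset\RR^2$ be a smooth bounded body with constant coefficients whose boundary contains a segment. There are $T>0$ and $u_0,u_1\in C^\infty(\bar\Omega)$ for which \eqref{S} with $f=0$ has two different classical solutions. Both conserve energy.
\end{corollary}

\begin{proof}
We may assume that $\Omega$ coincides with $\RR^2_+$ near the origin. Let $u$ and $w$ be as above. Let $0\leq\psi\leq1$ be a cutoff on $\partial\Omega$, supported in the segment and equal to $1$ near the origin. Since the boundary is noncharacteristic, the requirements
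$$v=\psi u-(1-\psi)\nu\quad\text{and}\quad\sigma(v)\nu=0\quad\text{on }\partial\Omega,\qquad Pv=O(d^\infty)$$
determine the Taylor series of $v$ in powers of $d$. Near the origin this series is that of $u$. By Borel's lemma there is a smooth $v$ on $[0,1]\times\bar\Omega$ with this series, equal to $u$ near the origin. Its gap $\psi a+1-\psi$ is positive except at $(t,x)=(0,0)$.

Let $v'$ solve $Pv'=-Pv$ with zero traction and zero initial data. The source vanishes to infinite order on $\partial\Omega$, so all compatibility conditions hold and $v'$ is smooth. By finite speed of propagation, $v'=0$ near the origin for small $t$.

Thus $u^\sharp=v+v'$ is a traction-free solution of $Pu^\sharp=0$ that equals $u$ near the origin for small $t$. By continuity its gap is positive on the rest of the boundary for small $t$. As $w$ is supported in $|(x,y)|\leq Ct$, both $u^\sharp$ and $u^\sharp+w$ solve \eqref{S} on a short interval. They conserve energy by \eqref{energy}.
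\end{proof}

\begin{remark}
These results do not decide whether \eqref{S} has a weak solution for all data of finite energy. They also leave open the uniqueness question for the scalar wave equation in a curved domain, where \eqref{neg} has no analogue.
\end{remark}

\section*{Appendix}

\subsection*{Well-posedness and estimates for the direct problem}

Let $\vartheta$ be a cutoff on $[0,\infty)$, equal to $1$ near $0$, with support so small that $d$ is smooth where $\vartheta(d)\neq0$. Given a pressure $G$, extended smoothly to the interior, put
$$Z=-(\lambda+2\mu)^{-1}G\,d\,\vartheta(d)\nabla d.$$
By \eqref{lift}, $\sigma(Z)\nu=-G\nu$. Subtracting $Z$ reduces the traction problem to
\begin{equation}\label{V}
PV=F,\qquad\sigma(V)\nu=0,\qquad\text{where }F=-PZ.
\end{equation}

By Korn's inequality, the operator $-\rho^{-1}\dv\sigma$ with zero traction is self-adjoint and nonnegative in $L^2(\Omega;\rho\,dx)$, with form domain $H^1$. If $F$ is smooth and causal, Duhamel's formula gives a unique causal solution of \eqref{V} that is smooth in time with values in $H^1$. The traction problem is elliptic, so the solution is smooth up to the boundary. Finite speed of propagation follows from the energy inequality on backward cones.

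\medskip
\noindent{\it Proof of Lemma \ref{Lest}.}
Magnification by $\ell^{-1}\geq1$ does not increase the bounds on the derivatives of the coefficients and of the boundary charts. So we can use one cutoff $\vartheta$ for all $\cO$. Then $V=W-Z$ solves \eqref{V}, and
$$|Z|_N+|F|_N\leq C|G|_{N+2}$$
uniformly. For $y_0\in\cO$ and a small $\theta>0$, let $\varphi=e^{-\theta\langle y-y_0\rangle}$ and
$$E(\tau)=\int_\cO\varphi\,\big(\rho|\partial_\tau V|^2+\sigma(V):\nabla V\big)dy.$$
We have $|\nabla\varphi|\leq\theta\varphi$ and $|\sigma(V)|^2\leq C\,\sigma(V):\nabla V$. Integration by parts gives
$$E'=2\int_\cO\varphi\,F\cdot\partial_\tau V\,dy-2\int_\cO\big(\sigma(V)\nabla\varphi\big)\cdot\partial_\tau V\,dy\leq C\theta E+C_\theta|F|_0\,e^{\tau/2}E^{1/2}.$$
Fix $\theta$ with $C\theta\leq1/2$. By hypothesis $E=O(e^\tau)$ as $\tau\to-\infty$, so $e^{-\tau/2}E\to0$. Gronwall's inequality from $-\infty$ then yields
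$$E(\tau)^{1/2}\leq C|F|_0\,e^{\tau/2}.$$

Let $\|\cdot\|_{(N)}$ be the supremum over $y_0$ of the norms of $H^N(\cO\cap B(y_0,1))$. The last bound applies to every time derivative of $V$. Together with one integration in time for the case $j=0$, it gives
$$\|\partial_\tau^jV(\tau)\|_{(0)}\leq C_j|F|_j\,e^{\tau/2},\qquad j\geq0.$$

The local elliptic estimates for the traction problem \cite{ADN} state that a field $X$ with zero traction satisfies
$$\|X\|_{(N+2)}\leq C\big(\|\dv\sigma(X)\|_{(N)}+\|X\|_{(0)}\big).$$
The constant depends only on $N$, on the ellipticity constants, and on bounds for the coefficients and the charts. It is therefore the same for all $\cO$. We apply this to $X=\partial_\tau^jV$, for which
$$\dv\sigma(X)=\rho\,\partial_\tau^{j+2}V-\partial_\tau^jF.$$
By induction on $N$, each $\|\partial_\tau^jV(\tau)\|_{(N)}$ is bounded by $C|F|_{N'}e^{\tau/2}$ for some $N'$ depending on $j$ and $N$. The Sobolev embedding completes the proof. \hfill$\blacksquare$

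\renewcommand{\refname}{\centerline{\large\sc References}}
\end{document}
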